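\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\cel}{\operatorname{cel}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\her}{\operatorname{her}}

\title{Exact exponential length and the radius of comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

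\begin{abstract}
We show that the exponential length of every unital \CA\ is an integer multiple of $\pi$ or is infinite. All of the values $\pi,2\pi,\dots,\infty$ are taken by simple ${\cal Z}$-stable \CA s. If $A$ has stable rank one, we compute the exponential length of each $u\in U_0(A)$:
$$
\cel(u)=\inf\{L>0:\ N(L)\le x\le N(-L)-[1]\ \text{ for some } x\in K_0(A)\},
$$
where $N$ is an explicit function which counts the eigenvalues of $u$ in the Cuntz semigroup. We deduce that the supremum of the lengths of the stable homotopy classes of unitary paths with zero determinant is exactly $2\pi(1+r(A))$, where $r(A)$ is the signed radius of comparison. In particular Lin's bound $2\pi$, when required in each such class, is equivalent to strict comparison. We give simple AH-algebras of stable rank one in which the closed commutator subgroup has infinite exponential length.
\end{abstract}

\section{Introduction}

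Let $A$ be a unital \CA. A unitary $u$ in the identity component $U_0(A)$ can be joined to $1$ by a rectifiable path. The infimum of the lengths of these paths is the exponential length $\cel(u)$ (\cite{Ri}). One would like to compute this number from $u$. One would also like to know what the diameter $\cel(A)$ of $U_0(A)$ can be, and what it says about $A$.

We recall what is known. One has $\cel(A)=\pi$ when $A$ is purely infinite simple (\cite{Ph94}) and, more generally, when $A$ has real rank zero (\cite{Lin93}). One has $\cel(A)\le2\pi$ when $A$ absorbs ${\cal O}_\infty$ (\cite{Ph02}). In the presence of traces the determinant can force $\cel(A)=\infty$ (\cite{Ph95}). For this reason Lin \cite{Lin13} turned to the closed commutator subgroup $CU(A)$. He proved that $\cel_{CU}(A)\le2\pi$ for unital separable simple ${\cal Z}$-stable \CA s of rational tracial rank at most one, and that $\cel({\cal Z})\le3\pi$. The sharpness of $2\pi$ was studied in \cite{Lin13}, \cite{PW} and \cite{LLV}. The last of these shows that $\cel_{CU}(A)\ge2\pi$ for AH-algebras of slow dimension growth which do not have real rank zero. For non-nuclear algebras with a unique trace and strict comparison, a bound after matrix amplification is given in \cite{KS}. Recently Elliott, Li and Niu \cite[Section 11]{ELN26} computed the exponential length of the reduced free products which they classify.

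These results bound the length uniformly over a class of regular algebras, or compute it in examples. In this paper we determine it for each unitary, and we show that the bound $2\pi$ is itself a regularity property.

Our first result needs no hypothesis on $A$. We prove (\ref{Tquant}) that $e^{i\cel(u)}$ or $e^{-i\cel(u)}$ lies in the spectrum of $u$, and that
\begin{equation}\label{I1}
\cel(A)\in\{\pi,2\pi,3\pi,\dots\}\cup\{\infty\}.
\end{equation}
Every one of these values occurs (\ref{Eall}).

Now suppose that $A$ has stable rank one. It need not be simple, separable, nuclear or ${\cal Z}$-stable. Write $u=e^{ik_1}\cdots e^{ik_m}$ with $m$ odd, $k_j$ self-adjoint and $\|k_j\|<\pi$. Let $Q\in M_m(A)$ be the self-adjoint matrix with $\tan(k_j/2)$ on the diagonal, $i$ everywhere above it and $-i$ everywhere below it. The element $[Q_+]-\frac{m-1}{2}[1]$, formed from the Cuntz class of the positive part of $Q$, depends only on the homotopy class of the path given by the factorization. Applying this to $e^{-it}u$ gives an element $N(t)$, which counts the eigenvalues of a logarithm of $u$ that exceed $t$. Our main result (\ref{Tmain}) is that
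\begin{equation}\label{I2}
\cel(u)=\inf\{L>0:\ N(L)\le x\le N(-L)-[1]\ \text{ for some } x\in K_0(A)\}.
\end{equation}
Taking $x=0$ gives the infimum $\ell$ of the lengths of paths in the given stable homotopy class.

From this we obtain (\ref{Trc}) the identity
\begin{equation}\label{I3}
\sup\{\ell(\al):\ \al \text{ is a class with zero determinant}\}=2\pi(1+r(A)).
\end{equation}
Here $r(A)$ is the radius of comparison of Toms \cite{To}, taken with respect to traces and allowed to be negative. So $\cel_{CU}(A)\le2\pi$ for every \CA\ of stable rank one with strict comparison. Conversely, the bound $2\pi$ in each class with zero determinant forces strict comparison. In the converse one has to keep track of homotopy classes, and for $\cel_{CU}(A)$ itself we obtain a lower bound in terms of $r(A)$ only when $K_0(A)$ is totally ordered (\ref{Ctot}).

If $A$ is also simple, separable and infinite dimensional, with strict comparison, then (\ref{I2}) becomes a formula in traces (\ref{Tsimple}). We find that $\cel_{CU}(A)$ is $\pi$ or $2\pi$ according as $A$ has real rank zero or not, and that
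$$
\cel(A)=\pi(1+\lceil 2R\rceil),
$$
where $R$ is the covering radius of the image of $K_0(A)$ in $\Aff(T(A))$.

The matrix $Q$ is a generating quadratic form of the kind used to define the Maslov index (\cite{Gi}, \cite{BL}). The rule by which we multiply such forms is Liv\v{s}ic's product of colligations (\cite{Liv}). Following eigenvalues along a path to bound its length from below is the method of \cite{Lin13}, \cite{PW} and \cite{LLV}. The point here is that counting in the Cuntz semigroup gives the exact answer. The upper bound is proved by descent. Functional calculus shortens a class at unit speed until its length reaches a multiple of $\pi$. That level is crossed by means of the Riesz interpolation theorem of Antoine, Perera, Robert and Thiel \cite{APRT}. No classification theorem is used in the proofs of (\ref{I1}), (\ref{I2}) and (\ref{I3}).

\section{Notations}

\begin{df}
Let $A$ be a nonzero unital \CA. Let $CU(A)$ be the closure of the commutator subgroup of $U_0(A)$. For $u\in U_0(A)$ put
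$$
\cel(u)=\inf\Big\{\sum_j\|k_j\|:\ u=\prod_je^{ik_j},\ k_j\in A_{s.a.}\Big\}.
$$
This is the infimum of the lengths of paths from $1$ to $u$ (\cite{Ri}). If $\cel(u)<\pi$, then $-1\notin\spec(u)$ and $\cel(u)=\|\log u\|$. The suprema of $\cel(u)$ over $U_0(A)$ and over $CU(A)$ are denoted by $\cel(A)$ and $\cel_{CU}(A)$.

We write $T(A)$ for the tracial state space and $\rho_A:K_0(A)\to\Aff(T(A))$ for the pairing. Traces are extended to matrices without normalization.
\end{df}

\begin{df}\label{DG}
The piecewise smooth paths $p:[0,1]\to U(A)$ with $p(0)=1$ form a group under pointwise multiplication. By Bott periodicity a closed path has a class in $K_0(A)=\pi_1(U_\infty(A))$, and $t\mapsto e^{2\pi itP}$ has class $[P]$ for a projection $P$. Let $G(A)$ be the quotient of the group of paths by the closed paths of class zero. Thus two paths define the same element if they become homotopic, with fixed endpoints, in some $U(M_n(A))$.

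Write $u_\al$ for the endpoint of $\al\in G(A)$, and $e(h)$ for the class of $t\mapsto e^{ith}$, where $h\in A_{s.a.}$. The elements $e(h)$ generate $G(A)$, and $\al e(h)\al^{-1}=e(u_\al hu_\al^*)$. The kernel of $\al\mapsto u_\al$ is central. We identify it with a subgroup of $K_0(A)$, so that $e(2\pi)=[1]$.

Let $\ell(\al)$ be the infimum of the lengths of paths in $\al$. Equivalently, it is the infimum of $\sum\|k_j\|$ over factorizations $\al=\prod e(k_j)$. Then
$$
\cel(u)=\inf\{\ell(\al):u_\al=u\}.
$$
If $\ell(\al)<\pi$, then $\al=e(-i\log u_\al)$. It follows that $\ell(\al^{-1}\beta)$ is a complete bi-invariant metric on $G(A)$.
\end{df}

\begin{df}\label{Ddet}
For $\tau\in T(A)$ and a path $p$ in $\al$, the de la Harpe--Skandalis determinant is
$$
\Delta_\tau(\al)=-i\int_0^1\tau(p(t)^*p'(t))\,dt.
$$
It is a homomorphism with $\Delta_\tau(e(h))=\tau(h)$, and $\Delta_\tau(x)=2\pi\tau(x)$ on the class $x$ of a closed path. We write $\Delta(\al)=0$ if it vanishes for all $\tau$. We use two standard facts.
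\begin{itemize}
\item[(T1)] If $F\in\Aff(T(A))$ takes its values in an open interval, then there is $h\in A_{s.a.}$ with spectrum in that interval such that $\tau(h)=F(\tau)$ for all $\tau$ (\cite{CP}).
\item[(T2)] If $\Delta(\al)=0$, then $u_\al\in CU(A)$ (\cite{Tho}).
\end{itemize}
\end{df}

\begin{df}\label{DCu}
Denote by $\Cu(A)$ the Cuntz semigroup, by $[a]$ the class of a positive element $a$, and by $\her(a)$ the hereditary subalgebra which $a$ generates. An integer $j$ also stands for $j[1]$. If $a\precsim b$ and $\ep>0$, then $(a-\ep)_+$ is Cuntz equivalent to an element of $\her(b)$ (\cite[2.4]{Ro92}). For \CA s of stable rank one we use the following.
\begin{itemize}
\item[(C1)] If $x+[c]\le y+[(c-\ep)_+]$ for some $\ep>0$, then $x\le y$ (\cite[4.2, 4.3]{RW}). In particular classes of projections cancel, and every direct complement of a copy of $A$ in the module $A^m$ is isomorphic to $A^{m-1}$.
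\item[(C2)] If $a\precsim b$ and $\ep>0$, then there is a unitary $z$ in the unitization with $z(a-\ep)_+z^*\in\her(b)$ (\cite[2.4]{Ro92}).
\item[(C3)] If $x_i\le y_j$ in $\Cu(A)$ for $i,j=1,2$, then there is $y$ with $x_i\le y\le y_j$ for $i,j=1,2$ (\cite[Theorem 3.5]{APRT}).
\end{itemize}
Stable rank one passes to matrix algebras and to hereditary subalgebras. When $A$ has stable rank one, let $S(A)$ be the ordered monoid of formal differences $x-j$, with $x\in\Cu(A)$ and $j\in\Z$ (compare \cite{Rob}). By (C1) it contains $\Cu(A)$ and the ordered group $K_0(A)$, and $1\not\le0$ in it. The rank functions $d_\tau([a])=\lim_n\tau(a^{1/n})$ extend to $S(A)$.
\end{df}

\begin{df}\label{Dnu}
For self-adjoint $Q\in M_m(A)$ put $\nu(Q)=[Q_+]$. If $Q\le P$ and $P\ge0$, then $Q_+^2\le Q_+^{1/2}PQ_+^{1/2}$, so $Q_+\precsim P$. Hence $\nu$ is monotone, and it is invariant under congruence $Q\mapsto X^*QX$, $X\in GL_m(A)$. It is additive on direct sums. On invertible matrices it is locally constant, with values in $K_0(A)$. Also $\nu(Q)=\sup_{\ep>0}\nu(Q-\ep)$, and the class of a projection which lies below $\nu(Q)$ lies below some $\nu(Q-\ep)$. Finally, for $\ep>0$,
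\begin{equation}\label{compl}
\nu(Q)+\nu(-Q)\le m\le\nu(Q+\ep)+\nu(-Q).
\end{equation}
\end{df}

\begin{df}\label{Drc}
Suppose that $T(A)\ne\emptyset$. Let $r(A)\in[-1,\infty]$ be the infimum of those $r\in\R$ for which
\begin{equation}\label{rcomp}
d_\tau(a)+r<d_\tau(b)\ \text{ for all }\tau\in T(A)\quad\text{implies}\quad a\precsim b,
\end{equation}
for all positive matrices $a,b$ over $A$. For exact $A$, $\max\{r(A),0\}$ is the radius of comparison of \cite{To}. We say that $A$ has \emph{strict comparison} if (\ref{rcomp}) holds for $r=0$.

Strict comparison is equivalent to $r(A)\le0$. Indeed, suppose that $d_\tau(a)<d_\tau(b)$ for all $\tau$, and let $\dt>0$. Choose a continuous $f:[0,\infty)\to[0,1]$ with $f(0)=0$ and $f=1$ on $[\dt,\infty)$. The lower semicontinuous function $d_\tau(b)-\tau(f(a))$ has a positive minimum. So $r(A)\le0$ gives $(a-\dt)_+\precsim b$.
\end{df}

\section{The values of exponential length}

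In this section $A$ is an arbitrary unital \CA.

\begin{lem}\label{Lvar}
Let $K,L>0$, and put $J=2KL$ and $M=1+2JL$. Let $u\in U_0(A)$ with $\cel(u)<L$, and let $f:\T\to[-1,1]$ be continuous with
\begin{equation}\label{fcond}
1-K|z-e^{-iL}|^2\le f(z)\le-1+K|z-e^{iL}|^2\quad\text{for all }z\in\spec(u).
\end{equation}
Then, for $0\le s\le\min\{1/J,1/M\}$,
$$
\cel(ue^{isf(u)})\le L-s+2M^2s^2.
$$
\end{lem}

\begin{proof}
Choose a piecewise smooth path $p$ from $1$ to $u$ such that $h(t)=-ip(t)^*p'(t)$ has norm at most $L$. Put $\bar h=\int_0^1h(t)\,dt$. Differentiating $e^{-iLt}p(t)$ gives
$$
e^{-iL}u-1=-i\int_0^1e^{-iLt}p(t)(L-h(t))\,dt.
$$
By the Cauchy--Schwarz inequality, and since $0\le L-h(t)\le 2L$,
$$
|u-e^{iL}|^2\le\int_0^1(L-h(t))^2\,dt\le2L(L-\bar h).
$$
In the same way $|u-e^{-iL}|^2\le2L(L+\bar h)$. So (\ref{fcond}) gives
$$
-(JL-1)\le J\bar h+f(u)\le JL-1.
$$
Put $k(t)=f(u)+J(\bar h-h(t))$. Then $\|k(t)\|\le M$ and $\int_0^1k(t)\,dt=f(u)$. Let $q$ solve $q'=iskq$ with $q(0)=1$. The speed of the unitary path $pq$ is
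$$
\|h+sk\|=\|(1-sJ)h+s(J\bar h+f(u))\|\le(1-sJ)L+s(JL-1)=L-s.
$$
Both $q(1)$ and $e^{isf(u)}$ are within $M^2s^2/2$ of $1+isf(u)$. So they are joined by a path of length at most $2M^2s^2$.
\end{proof}

\begin{thm}\label{Tquant}
Let $A$ be a unital \CA.
\begin{enumerate}
\item[(1)] If $u\in U_0(A)$, then $e^{i\cel(u)}$ or $e^{-i\cel(u)}$ belongs to $\spec(u)$.
\item[(2)] Either $\cel(A)=\infty$, or $\cel(A)$ is a positive integer multiple of $\pi$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Put $D=\cel(u)$. We may assume that $D>0$. If neither of $e^{\pm iD}$ is in $\spec(u)$, then (\ref{fcond}) holds with $f=0$ and a fixed $K$, for all $L$ near $D$. Letting $L\downarrow D$ in \ref{Lvar}, we find a constant $C$ with $D\le D-s+Cs^2$ for all small $s>0$. This is impossible.

(2) We have $\cel(A)\ge\cel(-1)=\pi$. Suppose that $D=\cel(A)$ is finite and not in $\pi\Z$. Then $e^{iD}\ne e^{-iD}$. Choose a smooth $f:\T\to[-1,1]$ which is $-1$ near $e^{iD}$ and $1$ near $e^{-iD}$. There is $K$ such that (\ref{fcond}) holds on all of $\T$, for all $L$ near $D$. By \ref{Lvar} there is $C$ such that
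$$
\cel(ue^{isf(u)})\le D-s+Cs^2
$$
for all $u\in U_0(A)$ and all small $s>0$, uniformly in $u$. For small $s$ the map $z\mapsto ze^{isf(z)}$ is a homeomorphism of $\T$, and its inverse has the form $z\mapsto ze^{ig(z)}$ with $g$ real and continuous. Hence $u\mapsto ue^{isf(u)}$ maps $U_0(A)$ onto itself. Again $D\le D-s+Cs^2$, a contradiction.
\end{proof}

The first gap, between $\pi$ and $2\pi$, is also present for $CU(A)$ when $A$ is simple.

\begin{thm}\label{Tgap}
If $A$ has real rank zero, then $\cel(A)=\pi$. Otherwise $\cel(A)\ge2\pi$. If $A$ is simple and infinite dimensional, the same holds for $\cel_{CU}(A)$.
\end{thm}

\begin{proof}
Real rank zero gives $\cel(A)\le\pi$ by \cite{Lin93}. If $A$ is not commutative, it contains $x$ with $x^2=0$ and $\|x\|^2=\pi$. Then $\exp(i(x^*x-xx^*))$ is in $CU(A)$ and has $-1$ in its spectrum. This proves the assertions on real rank zero.

Let $c\in A_{s.a.}$ and $\dt>0$. Choose a continuous $g:\R\to[0,1]$ with $g=1$ on $(-\infty,-\dt]$ and $g=0$ on $[\dt,\infty)$. Put $b=g(c)$ and $u=e^{2\pi ib}$. We claim that if $\cel(u)<2\pi$, then $c$ is within $2\dt$ of an invertible self-adjoint element.

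Let $w$ be the midpoint of a path from $1$ to $u$ of length less than $2\pi$. Then $1+w$ and $u+w$ are invertible. Write $w=(1+iz)(1-iz)^{-1}$ with $z\in A_{s.a.}$, and put $C=\cos\pi b$ and $s=(\sin\pi b)^{1/2}$. Since
$$
(u+w)(1-iz)=2e^{i\pi b}(C+s^2z),
$$
the element $W=C+s^2z$ is invertible. Put $T=C+szs$, so that $Ws=sT$. If $T\xi_n\to0$ for unit vectors $\xi_n$ in some representation, then $s\xi_n\to0$, and then $C\xi_n\to0$. This contradicts $C^2+s^4=1$. So the self-adjoint element $T$ is invertible. It acts as $1$ on $(c-\dt)_+$ and as $-1$ on $(c+\dt)_-$, and so does the symmetry $\Sigma=T|T|^{-1}$. Hence
$$
c'=\Sigma\,(\dt+(|c|-\dt)_+)=\dt\Sigma+(c-\dt)_+-(c+\dt)_-
$$
is self-adjoint and invertible, and $\|c'-c\|\le2\dt$. This proves the claim. Thus $\cel(A)<2\pi$ implies real rank zero.

Now let $A$ be simple and infinite dimensional, with $\cel_{CU}(A)+4\pi/n<2\pi$ for some $n$. By Glimm's lemma, $A$ contains $n$ mutually orthogonal, mutually equivalent, nonzero positive elements. Let $B$ be the hereditary subalgebra generated by one of them. For a positive contraction $b\in B$ we have $\tau(b)\le1/n$ for all $\tau$. By (T1) and (T2) there is $h$ with $\|h\|\le2/n$ and $e^{2\pi ib}e^{-2\pi ih}\in CU(A)$; take $h=0$ if there are no traces. So $\cel(e^{2\pi ib})<2\pi$.

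Let $c\in t+B_{s.a.}$ with $t>\dt$. Then $g(c)\in B$, so the claim applies. Moreover $T\in1+B$, so $c'\in\C1+B$. The case $t<0$ follows by changing sign. Hence $\C1+B$ has real rank zero. So does $B$, and so does $A$, which is Morita equivalent to $B$ (\cite{BP}).
\end{proof}

\section{Counting eigenvalues}

From here on $A$ is a unital \CA\ of stable rank one.

\begin{df}\label{Dword}
A \emph{pair} of size $m$ consists of a self-adjoint $Q\in M_m(A)$ and a column $v\in A^m$. It is \emph{congruent} to $(X^*QX,X^*v)$ for $X\in GL_m(A)$. The product
$$
(Q_1,v_1)*(Q_2,v_2)=\left(\begin{pmatrix}Q_1&iv_1v_2^*\\-iv_2v_1^*&Q_2\end{pmatrix},\begin{pmatrix}v_1\\v_2\end{pmatrix}\right)
$$
is associative and respects congruence.

A \emph{word} is a sequence $w=(k_1,\dots,k_m)$ in $A_{s.a.}$ with $\|k_j\|<\pi$. It represents $e(w)=e(k_1)\cdots e(k_m)$, and its pair is
$$
(Q_w,v_w)=(\tan(k_1/2),1)*\cdots*(\tan(k_m/2),1).
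$$
The word is \emph{odd} if $m$ is odd, and \emph{closed} if $e(w)$ has endpoint $1$. For odd $w$ put
$$
\ind(w)=\nu(Q_w)-\tfrac{m-1}{2}\in S(A).
$$
The word $\bar w=(-k_m,\dots,-k_1)$ represents $e(w)^{-1}$. Its matrix is $-Q_w$ with the order of the coordinates reversed.
\end{df}

\begin{lem}\label{Lalg}
Let $w$ be an odd word with pair $(Q,v)$ and endpoint $u$.
\begin{enumerate}
\item[(1)] The matrix $Q+ivv^*$ is invertible, and $y=(Q+ivv^*)^{-1}v$ satisfies
\begin{equation}\label{yid}
v^*y=\frac{1+u}{2i},\qquad Qy=v\,\frac{1-u}{2}.
\end{equation}
\item[(2)] If $\|k\|<\pi$, then $Q_{(w,k,0)}$ is congruent to $(Q+v\tan(k/2)v^*)\oplus B$, where $\nu(B)=\nu(-B)=1$. In particular $\ind(w,0,0)=\ind(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a product of two pairs,
$$
Q+ivv^*=\begin{pmatrix}Q_1+iv_1v_1^*&2iv_1v_2^*\\0&Q_2+iv_2v_2^*\end{pmatrix}.
$$
So invertibility passes to products. Inverting the triangular matrix shows that the element $1-2iv^*(Q+ivv^*)^{-1}v$ is multiplicative. For $(\tan(k/2),1)$ it equals $-e^{ik}$. Hence $1-2iv^*y=-u$. The second identity follows from $Qy=v-ivv^*y$.

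(2) Put $c=\tan(k/2)$. The lower right block of $Q_{(w,k,0)}$, and its inverse, are
$$
B=\begin{pmatrix}c&i\\-i&0\end{pmatrix},\qquad B^{-1}=\begin{pmatrix}0&i\\-i&-c\end{pmatrix}.
$$
The upper right block is $(iv,iv)$. So the Schur complement of $B$ is $Q+vcv^*$. Deforming $c$ to $0$ shows that $\nu(B)=\nu(-B)=1$.
\end{proof}

\begin{lem}\label{Lclosed}
Let $w$ be a closed odd word. Then $\ind(w)$ is the class of $e(w)$ in $K_0(A)$. If $(w',w,w'')$ is an odd word, then
\begin{equation}\label{collapse}
\ind(w',w,w'')=\ind(w',0,w'')+\ind(w).
\end{equation}
\end{lem}

\begin{proof}
Let $(Q,v)$ be the pair of $w$, of size $m$. By (\ref{yid}), $\xi=iy$ satisfies $v^*\xi=1$ and $Q\xi=0$. Thus $A^m=\xi A\oplus\ker v^*$, and $\ker v^*\cong A^{m-1}$ by (C1). So $(Q,v)$ is congruent to $(0\oplus D,\,1\oplus0)$. The matrix $D$ is invertible because $Q+ivv^*$ is. In a product of pairs, $D$ splits off as a direct summand. This gives (\ref{collapse}).

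The matrix $Q-vv^*$ is congruent to $(-1)\oplus D$. So it is invertible and $\nu(Q-vv^*)=\nu(Q)$. Hence $\ind$ takes values in $K_0(A)$ on closed odd words, and is locally constant there.

A closed word describes a loop of broken geodesics. Append many pairs of zeros, which does not change $\ind$. By sliding the break points along the loop, we deform the result, through closed words, into the word obtained by sampling the loop at equally spaced times. A homotopy of loops, sampled finely enough, also gives a path of closed words (compare \cite[\S16]{Mi}). Thus $\ind(w)$ depends only on the homotopy class of the loop.

All this applies to $M_n(A)$. The index is additive on direct sums of words, and vanishes on the zero words. It therefore induces an additive map $\pi_1(U_\infty(A))\to K_0(A)$. It remains to evaluate this map on the loop of a projection $P$, which is represented by $\frac{2\pi}{3}(P,P,P)$. The scalar matrices of $\frac{2\pi}3(1,1,1)$ and of $(0,0,0)$ have eigenvalues $0,\sqrt3,2\sqrt3$ and $-\sqrt3,0,\sqrt3$. So the index is $2[P]+[1-P]-[1]=[P]$, where $1$ is the unit of $M_n(A)$.
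\end{proof}

\begin{lem}\label{Lwell}
If $w$ and $w'$ are odd words with the same endpoint, then $\ind(w')=\ind(w)+x$, where $x\in K_0(A)$ is the class of $e(w)^{-1}e(w')$.
\end{lem}

\begin{proof}
Consider the odd word $(w,\bar w,0,w',0)$. Its subwords $(w,\bar w,0)$ and $(\bar w,0,w')$ are closed and odd, with classes $0$ and $x$. Applying (\ref{collapse}) to each of them gives
$$
\ind(0,w',0)=\ind(w,0,0)+x=\ind(w)+x.
$$
The case $w=w'$ shows that $\ind(0,w',0)=\ind(w')$.
\end{proof}

\begin{df}\label{DN}
For $\al\in G(A)$ put $\ind(\al)=\ind(w)$, where $w$ is any odd word which represents $\al$. The \emph{counting function} of $\al$ is
$$
N_\al(t)=\ind(e(-t)\al),\qquad t\in\R.
$$
By \ref{Lwell}, $N_{\al x}=N_\al+x$ for the class $x$ of a closed path. In particular
\begin{equation}\label{period}
N_\al(t-2\pi)=N_\al(t)+1.
\end{equation}
The construction is natural for unital homomorphisms.
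\end{df}

The next lemma describes $\ind$ near a given element.

\begin{lem}\label{Lchart}
Let $\al$ be represented by a word of length $m=2q+1$, with pair $(Q,v)$ and endpoint $u$. For $k\in A_{s.a.}$ with $\|k\|<\pi$, put $Q(k)=Q+v\tan(k/2)v^*$.
\begin{enumerate}
\item[(1)] $\ind(\al e(k))=\nu(Q(k))-q$ and $\ind((\al e(k))^{-1})=\nu(-Q(k))-q$.
\item[(2)] For each $\ep\in(0,\pi)$ there is $\eta>0$ with $\nu(Q+\eta)\le\nu(Q(\ep))$.
\item[(3)] If $g\in C(\T)_{s.a.}$ vanishes near $1$, then $\nu(Q(sg(u)))\le\nu(Q)$ for all small $s>0$.
\item[(4)] For each $\ep>0$, every self-adjoint matrix sufficiently close to $Q$ is congruent to some $Q(k)$ with $\|k\|<\ep$.
\item[(5)] If $Q$ is invertible, then $1\notin\spec(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \ref{Lalg}(2).

(2) Since $Q+ivv^*$ is invertible, $Q^2+vv^*\ge\dt$ for some $\dt>0$. Choose $0<\theta\le\tan(\ep/2)$ with $\theta\|Q\|<1$. Then $Q(\ep)\ge Q-\theta Q^2+\theta\dt$. The function $t-\theta t^2+\theta\dt$ is positive on $[-\eta,\|Q\|]$ for some $\eta>0$.

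(3) There is $C$ with $\tan(sg(u)/2)\le Cs|1-u|^2$ for small $s$. By (\ref{yid}),
$$
v|1-u|^2v^*=4Qyy^*Q\le4\|y\|^2Q^2.
$$
So $Q(sg(u))\le Q+C'sQ^2$ for a constant $C'$. If $C's\|Q\|<1$, the right side has the same value of $\nu$ as $Q$.

(4) The smooth map $(X,c)\mapsto X^*(Q+vcv^*)X$, from $M_m(A)\times A_{s.a.}$ to $M_m(A)_{s.a.}$, has derivative $(Y,c)\mapsto Y^*Q+QY+vcv^*$ at $(1,0)$. Put $R=(Q+ivv^*)^{-1}$. For self-adjoint $Z$, expanding
$$
Z=(QR+ivv^*R)\,Z\,(QR+ivv^*R)^*
$$
shows that $Z$ is in the range of the derivative. By Graves' theorem \cite{Gr}, a $C^1$ map between Banach spaces is open at each point where its derivative is onto. Take $k=2\arctan c$.

(5) By (\ref{yid}), $1+u=z(1-u)$ with $z=iv^*Q^{-1}v$. So $(1+z)(1-u)=2$, and the normal element $1-u$ is invertible.
\end{proof}

\begin{lem}\label{LN}
Let $\al\in G(A)$ and $t\in\R$.
\begin{enumerate}
\item[(1)] If $k\in A_{s.a.}$ and $a\le k\le b$ with $a,b\in\R$, then
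$$
N_\al(t-a)\le N_{\al e(k)}(t)\le N_\al(t-b).
$$
The function $N_\al$ is non-increasing, and $N_\al(t)=\sup_{s>t}N_\al(s)$. Also $N_1=0$ on $[0,2\pi)$.
\item[(2)] For every $\ep>0$,
$$
N_\al(-t)+N_{\al^{-1}}(t)\le1\le N_\al(-t-\ep)+N_{\al^{-1}}(t).
$$
\item[(3)] If $N_\al$ is constant near $t$, with value in $K_0(A)$, then $e^{it}\notin\spec(u_\al)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $|a|,|b|<\pi$, then $Q(a)\le Q(k)\le Q(b)$, and \ref{Lchart}(1) applies. In general write $e(k)=e(k/n)^n$, and use the fact that $e(a/n)$ and $e(b/n)$ are central. The supremum formula holds because $Q(-\ep)$ increases to $Q$ in norm as $\ep\downarrow0$. For $|t|<\pi$ we have $N_1(t)=\nu(-\tan(t/2))$. With (\ref{period}) and monotonicity, this determines $N_1$.

(2) Apply \ref{Lchart}(1),(2) to $e(t)\al$, and use (\ref{compl}).

(3) Apply \ref{Lchart} to $e(-t)\al$. Then $\nu(Q)\in K_0(A)$, and by \ref{Lchart}(2), $\nu(Q+\eta)=\nu(Q)=\nu(Q-\eta)$ for small $\eta>0$. If $f\ge0$ is continuous and supported in $(-\eta,\eta)$, then $\nu(Q-\eta)+[f(Q)]\le\nu(Q+\eta)$. Cancelling gives $f(Q)=0$. So $Q$ is invertible, and \ref{Lchart}(5) applies.
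\end{proof}

We now show that, up to small errors, every element of $S(A)$ which comes from a matrix is a value of a counting function.

\begin{lem}\label{Lreal}
Let $H\in M_m(A)_{s.a.}$, $j\in\Z$, $\eta>0$ and $0<\ep<\pi$. There is $\al\in G(A)$ such that
$$
\nu(H)-j\le N_\al(t)\le\nu(H+\eta)-j\quad\text{for all }t\in[\ep,2\pi-\ep].
$$
Moreover, every element of $K_0(A)$ is the class of a closed path in $U(A)$.
\end{lem}

\begin{proof}
We first show that the pairs which are congruent to the pair of a word are dense among all pairs $(Q,v)$ of size $m$. By stable rank one we may assume that the first entry of $v$ is invertible. If $m=1$, the pair is then congruent to some $(c,1)$, and $c=\tan(k/2)$ with $\|k\|<\pi$.

Let $m>1$. Choose $\xi\in A^m$ with $v^*\xi=1$, and put $\zeta=(Q-ivv^*)\xi$. The element $\zeta^*\xi=\xi^*Q\xi+i$ is invertible, so $A^m=\ker\zeta^*\oplus\xi A$. By (C1) there is an isomorphism $X_1:A^{m-1}\to\ker\zeta^*$. Since $X_1^*Q\xi=iX_1^*v$, the invertible matrix $(X_1,\xi)$ gives a congruence from $(Q,v)$ to
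$$
(X_1^*QX_1,X_1^*v)*(\xi^*Q\xi,1).
$$
The product is continuous, so induction on $m$ proves the density.

Adding a summand $-\eta$ to $H$, we may assume that $m=2q+1$. Choose $(Q,v)$ congruent to the pair of a word $w$, and so close to $(H+\eta/2,0)$ that
$$
H\le Q+\tan(s/2)vv^*\le H+\eta\quad\text{for }|s|\le\pi-\ep.
$$
By \ref{Lchart}(1) and (\ref{period}), $\al=e(w)e(\pi+2\pi(q-j))$ has the required property.

Finally, write $x\in K_0(A)$ as $\nu(H)-j$ with $H$ a symmetry, and take $\eta=1/2$ and $\ep=1$. Then $N_\al=x$ on $[1,2\pi-1]$. By \ref{LN}(3), $u_\al=e^{ik}$ with $\|k\|\le1$. So $\al=e(k)x'$, where $x'$ is the class of a closed path. By \ref{LN}(1), $N_{e(k)}(\pi)=0$. Hence $x'=N_\al(\pi)=x$.
\end{proof}

Let $\arg_t:\T\to(t-2\pi,t]$ be the branch of the argument. For $\tau\in T(A)$, the number $\tau(\arg_tu)$ is the integral of $\arg_t$ against the spectral measure of $u$.

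\begin{lem}\label{Ltrace}
For $\al\in G(A)$, $\tau\in T(A)$ and $t\in\R$,
$$
2\pi\,d_\tau(N_\al(t))=\Delta_\tau(\al)-\tau(\arg_tu_\al).
$$
\end{lem}

\begin{proof}
We pass to the finite von Neumann algebra $\pi_\tau(A)''$, which has stable rank one. It contains $h=\arg_tu_\al$. There $\al=e(h)x$, where $x$ is the class of a closed path and $2\pi\tau(x)=\Delta_\tau(\al)-\tau(h)$. Since $t-2\pi\le h\le t$, \ref{LN}(1) gives $N_{e(h)}(t)\le0\le N_{e(h)}(s)$ for $s<t$. Hence
$$
d_\tau(N_\al(t))\le\tau(x)\le d_\tau(N_\al(s))\quad\text{for }s<t.
$$
So the formula holds wherever the monotone function $d_\tau\circ N_\al$ is continuous. Both sides are right continuous in $t$.
\end{proof}

\section{Exponential length in stable rank one}

\begin{df}\label{Dlam}
For $\al\in G(A)$ put
$$
\lambda(\al)=\inf\{t:N_\al(t)\le0\},\qquad \Lambda(\al)=\max\{\lambda(\al),\lambda(\al^{-1})\}.
$$
By \ref{LN}(1), $\lambda(1)=0$, and $\lambda$ and $\Lambda$ are $1$-Lipschitz for the metric of \ref{DG}. So they are finite, and $\Lambda\le\ell$. The infimum which defines $\lambda$ is attained. By \ref{LN}(2),
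\begin{equation}\label{Laminf}
\Lambda(\al)=\inf\{L:\ N_\al(L)\le0\ \text{ and }\ N_\al(-L)\ge1\}.
\end{equation}
These two conditions force $L>0$, so $\Lambda\ge0$.
\end{df}

\begin{lem}\label{Lzero}
If $\Lambda(\al)=0$, then $\al=1$.
\end{lem}

\begin{proof}
For $0<t<2\pi$ we have $N_\al(t)\le0$ and $N_\al(t)=N_\al(t-2\pi)-1\ge0$. By \ref{LN}(3), $u_\al=1$. So $\al$ is the class $x$ of a closed path, and $x=N_\al(\pi)=0$.
\end{proof}

\begin{lem}\label{Lnoncrit}
Suppose that $L=\Lambda(\al)\notin\pi\Z$. Then, for all small $s>0$, there is $\beta\in G(A)$ with $\ell(\al^{-1}\beta)\le s$ and $\Lambda(\beta)\le L-s$.
\end{lem}

\begin{proof}
Choose a continuous $f:\T\to[-1,1]$ which is $-1$ near $e^{iL}$ and $1$ near $e^{-iL}$. Put $u=u_\al$ and $\beta=\al e(sf(u))$. The function $g(z)=f(e^{iL}z)+1$ vanishes near $1$. Applying \ref{Lchart}(3) to $e(-L)\al$, we get, for small $s$,
$$
N_\beta(L-s)=\ind\big(e(-L)\al\,e(sg(e^{-iL}u))\big)\le N_\al(L)\le0.
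$$
So $\lambda(\beta)\le L-s$. Next, $\beta^{-1}=\al^{-1}e(s\check f(u^*))$, where $\check f(z)=-f(\bar z)$ is also $-1$ near $e^{iL}$. The same argument gives $\lambda(\beta^{-1})\le L-s$.
\end{proof}

When $L\in\pi\Z$, the two ends $e^{\pm iL}$ coincide and functional calculus cannot separate them. Riesz interpolation does so instead.

\begin{lem}\label{Lriesz}
Let $Q\in M_m(A)_{s.a.}$, and let $a,b\ge0$ be integers with $a+b\ge m$. Put
$$
{\cal E}=\{Z\in M_m(A)_{s.a.}:\ \nu(Z)\le a,\ \nu(-Z)\le b\}.
$$
If $Q\in{\cal E}$, then $Q$ is a limit of interior points of ${\cal E}$.
\end{lem}

\begin{proof}
Let $\ep>0$ and put $p=\max\{m-b,0\}$. Then $p\le a$, and $p\le\nu(Q+\ep)$ by (\ref{compl}) and (C1). By (C3) there is $[c]\in\Cu(A)$ with
$$
p,\ \nu(Q)\ \le\ [c]\ \le\ a,\ \nu(Q+\ep).
$$
For small $\gamma>0$, the class $[(c-\gamma)_+]$ still dominates $p$ and $\nu(Q-\ep/2)$. It is represented by a positive element $d$ of $B=\her((Q+\ep)_+)$, and we may assume that $\|d\|\le\ep$. Apply (C2) in $B$ to $(Q-\ep/2)_+\precsim d$. After conjugating $d$ by a unitary in the unitization of $B$, we have $(Q-\ep)_+\in\her(d)$. Put
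$$
Q'=(Q-\ep)_++d-(Q+\ep)_-.
$$
Then $\|Q'-Q\|\le2\ep$. The last term is orthogonal to $B$, so $Q'_+=(Q-\ep)_++d$, which is Cuntz equivalent to $d$. Thus $p\le\nu(Q')\le a$.

Choose $0<\dt<\ep$ with $p\le\nu(Q'-2\dt)$. If $\|Z-(Q'-\dt)\|\le\dt$, then $Q'-2\dt\le Z\le Q'$, so $p\le\nu(Z)\le a$. By (\ref{compl}) and (C1), $\nu(-Z)\le m-p\le b$. Hence $Q'-\dt$ is an interior point of ${\cal E}$, within $3\ep$ of $Q$.
\end{proof}

\begin{lem}\label{Lcrit}
If $\Lambda(\al)=j\pi$ with $j\ge1$ an integer, then $\al$ is a limit of elements $\beta$ with $\Lambda(\beta)<j\pi$.
\end{lem}

\begin{proof}
Apply \ref{Lchart} to $\al_0=e(-j\pi)\al$. We have $\ind(\al_0)\le0$ and
$$
\ind(\al_0^{-1})=N_{\al^{-1}}(-j\pi)=N_{\al^{-1}}(j\pi)+j\le j.
$$
So $\nu(Q)\le q$ and $\nu(-Q)\le q+j$. Since $2q+j\ge m$, \ref{Lriesz} applies with $a=q$ and $b=q+j$. The interior of ${\cal E}$ is invariant under congruence. By \ref{Lchart}(4), there are arbitrarily small $k\in A_{s.a.}$ such that $Q(k)$ is interior to ${\cal E}$. For such $k$, and for small $\dt>0$, both $Q(k+\dt)$ and $Q(k-\dt)$ lie in ${\cal E}$. With $\beta=\al e(k)$, \ref{Lchart}(1) gives
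$$
N_\beta(j\pi-\dt)\le0,\qquad N_{\beta^{-1}}(-j\pi-\dt)\le j.
$$
By (\ref{period}), the second inequality says that $N_{\beta^{-1}}(j\pi-\dt)\le0$. So $\Lambda(\beta)\le j\pi-\dt$.
\end{proof}

\begin{thm}\label{Tmain}
Let $A$ be a unital \CA\ of stable rank one, let $\al\in G(A)$ and let $u=u_\al$. Then
$$
\ell(\al)=\Lambda(\al)=\inf\{L>0:\ N_\al(L)\le0\le N_\al(-L)-1\},
$$
and
$$
\cel(u)=\inf\{L>0:\ N_\al(L)\le x\le N_\al(-L)-1\ \text{ for some }x\in K_0(A)\}.
$$
\end{thm}

\begin{proof}
We know that $\Lambda\le\ell$. We prove by induction on $j$ that $\ell(\al)=\Lambda(\al)$ whenever $\Lambda(\al)\le j\pi$. The case $j=0$ is \ref{Lzero}.

Assume the statement for $j$, and let $j\pi<\Lambda(\al)<(j+1)\pi$. The set
$$
{\cal X}=\{\beta\in G(A):\ j\pi\le\Lambda(\beta)\le\Lambda(\al)\}
$$
is a complete metric space. By Ekeland's principle \cite{Ek}, there is $\beta\in{\cal X}$ such that
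$$
\ell(\al^{-1}\beta)\le\Lambda(\al)-\Lambda(\beta)
$$
and such that $\Lambda(\beta')>\Lambda(\beta)-\ell(\beta^{-1}\beta')$ for all $\beta'\ne\beta$ in ${\cal X}$. If $\Lambda(\beta)>j\pi$, then \ref{Lnoncrit} contradicts the second property. So $\Lambda(\beta)=j\pi$, and
$$
\ell(\al)\le\ell(\beta)+\ell(\al^{-1}\beta)\le j\pi+(\Lambda(\al)-j\pi)=\Lambda(\al).
$$
The case $\Lambda(\al)=(j+1)\pi$ follows from \ref{Lcrit}, since $\ell$ and $\Lambda$ are continuous. With (\ref{Laminf}), this proves the first formula.

By \ref{Lreal}, the elements of $G(A)$ with endpoint $u$ are the $\al x^{-1}$, $x\in K_0(A)$. Their counting functions are $N_\al-x$. This gives the second formula.
\end{proof}

We can now identify the integer in \ref{Tquant}.

\begin{thm}\label{Tdiam}
Let $A$ be a unital \CA\ of stable rank one. Then $\cel(A)=\pi(1+\kappa)$, where $\kappa$ is the least integer $k\ge0$ with the following property, and $\kappa=\infty$ if there is none.

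$(P_k)$ For every self-adjoint matrix $H$ over $A$ and every $\eta>0$, there is $x\in K_0(A)$ with $\nu(H)\le x\le\nu(H+\eta)+k$.
\end{thm}

\begin{proof}
Assume $(P_k)$, and put $L=\pi(1+k)$. Let $\al\in G(A)$ and $\ep>0$. By \ref{Lchart}(1),(2), applied to $e(-L)\al$, there is $x\in K_0(A)$ with
$$
N_\al(L)\le x\le N_\al(L-\ep)+k=N_\al(-L-\ep)-1.
$$
By \ref{Tmain}, $\cel(u_\al)\le L+\ep$. So $\cel(A)\le\pi(1+k)$.

Conversely, suppose that $\cel(A)<L=\pi(2+k)-\ep$ with $0<\ep<\pi$. Given $H$ and $\eta$, choose $\al$ as in \ref{Lreal} with $j=0$. Apply \ref{Tmain} to $e(s)\al$, where $s=L-2\pi+\ep$. We obtain $x\in K_0(A)$ with
$$
\nu(H)\le N_\al(2\pi-\ep)\le x\le N_\al(-L-s)-1=N_\al(\ep)+k\le\nu(H+\eta)+k.
$$
So $\cel(A)<\pi(2+k)$ implies $(P_k)$. Since $\cel(A)\ge\pi$, the theorem follows.
\end{proof}

\section{Exponential length in $CU(A)$}

\begin{thm}\label{Trc}
Let $A$ be a unital \CA\ of stable rank one with $T(A)\ne\emptyset$. Then
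$$
\sup_{\Delta(\al)=0}\ell(\al)=\sup_{\Delta(\al)=0}\lambda(\al)=2\pi(1+r(A)).
$$
In particular $\cel_{CU}(A)\le2\pi(1+r(A))$.
\end{thm}

\begin{proof}
The kernel of $\Delta$ is a group, so the two suprema agree by \ref{Tmain}.

Let $\Delta(\al)=0$, let $r>r(A)$, and put $t=2\pi(1+r)$. Since $\arg_t>t-2\pi$, \ref{Ltrace} gives $d_\tau(N_\al(t))<-r$ for all $\tau$. By (\ref{rcomp}), $N_\al(t)\le0$. So $\lambda(\al)\le2\pi(1+r)$. Products of commutators in $U_0(A)$ lift to the kernel of $\Delta$, and $\cel$ is continuous. This also proves the last assertion.

For the reverse inequality, let $r<r(A)$. There are $a,b\in M_n(A)_+$ with $a\not\precsim b$ and $d_\tau(a)+r<d_\tau(b)$ for all $\tau$. Choose $\dt>0$ with $(a-2\dt)_+\not\precsim b$, and let $f$ be as in \ref{Drc}. As $\gamma\downarrow0$, the open sets
$$
\{\tau:\ \tau(f(a))+r<d_\tau((b-2\gamma)_+)\}
$$
increase to the compact space $T(A)$. So there is $0<\gamma<\dt$ with
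$$
d_\tau((a-\dt)_+)+r<d_\tau((b-2\gamma)_+)\quad\text{for all }\tau.
$$
Put $H=(a-2\dt)\oplus(\gamma-b)\in M_{2n}(A)$. Then
\begin{equation}\label{Hrank}
d_\tau(\nu(H+\gamma))\le d_\tau((a-\dt)_+)+n-d_\tau((b-2\gamma)_+)<n-r.
\end{equation}
Also $\nu(H)\not\le n$. Otherwise
$$
[(a-2\dt)_+]+[(\gamma-b)_+]\le n\le[b]+[(\gamma/2-b)_+],
$$
and (C1) would give $(a-2\dt)_+\precsim b$.

Let $0<\ep<\pi$, and choose $\al$ as in \ref{Lreal} with $j=n$ and $\eta=\gamma$. Then $N_\al(2\pi-\ep)\not\le0$, so $\lambda(\al)\ge2\pi-\ep$. By \ref{Ltrace} at $t=\ep$, and by (\ref{Hrank}),
$$
\Delta_\tau(\al)\le2\pi\,d_\tau(N_\al(\ep))+\ep<-2\pi r+\ep.
$$
By (T1) there is $h\ge2\pi r-\ep$ with $\tau(h)=-\Delta_\tau(\al)$ for all $\tau$. Then $\Delta(\al e(h))=0$, and by \ref{LN}(1),
$$
\lambda(\al e(h))\ge\lambda(\al)+2\pi r-\ep\ge2\pi(1+r)-2\ep.\qedhere
$$
\end{proof}

\begin{cor}\label{Csc}
Let $A$ be a unital \CA\ of stable rank one with $T(A)\ne\emptyset$. Then $A$ has strict comparison if and only if $\ell(\al)\le2\pi$ for every $\al\in G(A)$ with $\Delta(\al)=0$.
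\end{cor}

Suppose that $A$ is also simple, separable, nuclear and infinite dimensional. Then ${\cal Z}$-stability implies strict comparison (\cite{Ro04}), and the converse is proved in the recent preprint \cite{OAI}. With that result, which we do not use elsewhere, the bound in \ref{Csc} characterizes ${\cal Z}$-stability.

\begin{cor}\label{Ctot}
Let $A$ be a unital \CA\ of stable rank one such that $T(A)\neq\emptyset$ and $K_0(A)$ is totally ordered. Then
$$
\pi\,r(A)\le\cel_{CU}(A)\le2\pi(1+r(A)).
$$
\end{cor}

\begin{proof}
Let $r<r(A)$. By \ref{Trc} there is $\al$ with $\Delta(\al)=0$ and $\lambda(\al)\ge2\pi(1+r)$. By (T2), $u_\al\in CU(A)$. Let $x\in K_0(A)$, and choose an integer $j$ with $-j\le x\le1-j$. Since $N_\al+x\ge N_\al-j$,
$$
\lambda(\al x)\ge2\pi(1+r)-2\pi j.
$$
By \ref{Ltrace}, $\lambda(\beta)\ge\Delta_\tau(\beta)$ for all $\beta$ and $\tau$. So
$$
\lambda((\al x)^{-1})\ge-2\pi\tau(x)\ge2\pi(j-1).
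$$
Adding these, we get $2\ell(\al x)\ge2\pi r$ for every $x$. Thus $\cel(u_\al)\ge\pi r$.
\end{proof}

\begin{thm}\label{Tsimple}
Let $A$ be a unital, separable, simple, infinite dimensional \CA\ of stable rank one, with $T(A)\ne\emptyset$ and with strict comparison.
\begin{enumerate}
\item[(1)] Let $u=u_\al$ have spectrum $\T$. Then $\cel(u)$ is the infimum of those $L>0$ for which there is $x\in K_0(A)$ with
$$
\tau(\arg_{2\pi-L}u)\le\Delta_\tau(\al)+2\pi\tau(x)\le\tau(\arg_Lu)\quad\text{for all }\tau\in T(A).
$$
\item[(2)] $\cel_{CU}(A)=\pi$ if $A$ has real rank zero, and $\cel_{CU}(A)=2\pi$ otherwise.
\item[(3)] $\cel(A)=\pi(1+\lceil2R\rceil)$, where
$$
R=\sup_{F\in\Aff(T(A))}\ \inf_{x\in K_0(A)}\|F-\rho_A(x)\|\in[0,\infty].
$$
\end{enumerate}
\end{thm}

\begin{proof}
(1) By \ref{Ltrace}, the displayed inequalities say that $d_\tau(N_{\al x}(L))\le0$ and $d_\tau(N_{\al x}(-L))\ge1$. Traces are faithful and $\spec(u)=\T$, so both become strict when $L$ is increased. Now use strict comparison and \ref{Tmain}.

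(2) Combine \ref{Tgap} and \ref{Trc}.

(3) By \ref{Tdiam}, we must show that $(P_k)$ is equivalent to $2R\le k$.

Suppose that $2R\le k$, and let $H$ and $\eta$ be given. If $H+t$ is invertible for some $t\in[0,\eta]$, take $x=\nu(H+t)$. Otherwise $[-\eta,0]\subset\spec(H)$. Let $g$ be $0$ on $(-\infty,-\eta]$, $1$ on $[0,\infty)$ and linear in between, and put $F(\tau)=\tau(g(H))$. By simplicity there is $c>0$ with
$$
d_\tau(\nu(H))+c\le F(\tau)\le d_\tau(\nu(H+\eta))-c\quad\text{for all }\tau.
$$
Choose $x$ with $\|\rho_A(x)-F-k/2\|<k/2+c$. Then
$$
d_\tau(\nu(H))<\tau(x)<d_\tau(\nu(H+\eta))+k\quad\text{for all }\tau,
$$
and strict comparison gives $(P_k)$.

Conversely, assume $(P_k)$. Let $F\in\Aff(T(A))$ be strictly positive and let $\ep>0$. Since $A$ has strict comparison by traces, its quasitraces are traces (\cite{NR}). By Thiel's theorem \cite[Theorem 8.11]{Th}, there is a positive element of $A\otimes{\cal K}$ whose rank function is $F$. By Dini's theorem, a cut-down of it gives a positive matrix $a$ over $A$ and $\eta>0$ with
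$$
F(\tau)-\ep\le d_\tau((a-\eta)_+)\le d_\tau(a)\le F(\tau)\quad\text{for all }\tau.
$$
Applying $(P_k)$ to $H=a-\eta$, we get $x$ with $F-\ep\le\rho_A(x)\le F+k$. So $F+k/2$ is within $k/2+\ep$ of $\rho_A(K_0(A))$. Up to an integer, every continuous affine function has the form $F+k/2$. Hence $2R\le k$.
\end{proof}

\section{Examples}

\begin{exm}
Let $A=C([0,1],M_n)$. Cuntz comparison is decided by the pointwise rank, and ranks are integers. So $r(A)=-1/n$. The supremum in \ref{Trc} is $2\pi(n-1)/n$, the constant which appears in the examples of \cite{PW}.
\end{exm}

\begin{exm}
Theorem \ref{Tsimple} applies to every unital, separable, simple, exact, finite ${\cal Z}$-stable \CA\ (\cite{Ro04}). It also applies to the reduced \CA s of non-abelian free groups (\cite{DHR}, \cite{AGKP}). For these group algebras, and for ${\cal Z}$, there is a unique trace and $\rho_A(K_0(A))=\Z$. So $R=1/2$ and
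$$
\cel(A)=\cel_{CU}(A)=2\pi.
$$
Compare \cite[Section 5]{LLV} and \cite[Section 11]{ELN26}.
\end{exm}

\begin{exm}\label{Eall}
Let $k\ge1$ be an integer. Define $\rho:\Z[1/2]\oplus\Z\to\R^2$ by $\rho(p,q)=(p+kq,p-kq)$. Give the group the strict order induced by $\rho$, and the order unit $(1,0)$. By Elliott's range theorem \cite{El}, there is a unital separable simple nuclear \CA\ $A$ with this $K_0$-group, with two extremal traces, and with $\rho_A=\rho$. Tensoring with ${\cal Z}$, we may assume that $A$ is ${\cal Z}$-stable.

The closure of $\rho_A(K_0(A))$ is $\{(s,t):s-t\in2k\Z\}$. So $R=k/2$ and
$$
\cel(A)=(k+1)\pi.
$$
A UHF-algebra gives the value $\pi$. Two extremal traces together with $K_0(A)=\Z[1_A]$ give $\infty$. Thus every value allowed by \ref{Tquant} is taken by a simple separable nuclear ${\cal Z}$-stable \CA.
\end{exm}

\begin{exm}
Let $A$ be a Villadsen algebra of the first type whose seed space is a cube, of finite or infinite dimension. It is a unital simple AH-algebra of stable rank one (\cite{EHT}). The seed space is contractible, so $K_0(A)$ is an ordered subgroup of $\Q$. The radius of comparison is computed in \cite{ELN24}. With a suitable choice of multiplicities, it is a fixed positive multiple of the dimension of the cube. By \ref{Ctot}, $\cel_{CU}(A)$ then takes arbitrarily large finite values for finite dimensional cubes, and
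$$
\cel_{CU}(A)=\infty
$$
for the Hilbert cube. So the bound $2\pi$ of \cite{Lin13} fails for simple nuclear \CA s of stable rank one, and no other constant can replace it.
\end{exm}

\begin{thebibliography}{99}

\bibitem{AGKP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, {\em Strict comparison in reduced group \CA s}, arXiv:2412.06031.

\bibitem{APRT} R. Antoine, F. Perera, L. Robert and H. Thiel, {\em \CA s of stable rank one and their Cuntz semigroups}, Duke Math. J. {\bf 171} (2022), 33--99.

\bibitem{BL} J. Barge and J. Lannes, {\em Suites de Sturm, indice de Maslov et p\'eriodicit\'e de Bott}, Progr. Math. {\bf 267}, Birkh\"auser, 2008.

\bibitem{BP} L. G. Brown and G. K. Pedersen, {\em \CA s of real rank zero}, J. Funct. Anal. {\bf 99} (1991), 131--149.

\bibitem{CP} J. Cuntz and G. K. Pedersen, {\em Equivalence and traces on \CA s}, J. Funct. Anal. {\bf 33} (1979), 135--164.

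\bibitem{DHR} K. Dykema, U. Haagerup and M. R\o rdam, {\em The stable rank of some free product \CA s}, Duke Math. J. {\bf 90} (1997), 95--121.

\bibitem{Ek} I. Ekeland, {\em On the variational principle}, J. Math. Anal. Appl. {\bf 47} (1974), 324--353.

\bibitem{El} G. A. Elliott, {\em An invariant for simple \CA s}, Canadian Mathematical Society 1945--1995, Vol. 3, Canadian Math. Soc., 1996, 61--90.

\bibitem{EHT} G. A. Elliott, T. M. Ho and A. S. Toms, {\em A class of simple \CA s with stable rank one}, J. Funct. Anal. {\bf 256} (2009), 307--322.

\bibitem{ELN24} G. A. Elliott, C. G. Li and Z. Niu, {\em Remarks on Villadsen algebras}, J. Funct. Anal. {\bf 287} (2024).

\bibitem{ELN26} G. A. Elliott, C. G. Li and Z. Niu, {\em Classification of reduced free products of nuclear \CA s}, arXiv:2610.36459.

\bibitem{Gi} A. B. Givental, {\em Nonlinear generalization of the Maslov index}, Adv. Soviet Math. {\bf 1} (1990), 71--103.

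\bibitem{Gr} L. M. Graves, {\em Some mapping theorems}, Duke Math. J. {\bf 17} (1950), 111--114.

\bibitem{KS} S. Kunnawalkam Elayavalli and C. Schafhauser, {\em Negative resolution to the $C^*$-algebraic Tarski problem}, arXiv:2503.10505.

\bibitem{LLV} C. G. Li, L. Li and I. Vel\'azquez Ruiz, {\em $C^*$ exponential length of commutators unitaries in AH algebras}, arXiv:1807.09018.

\bibitem{Lin93} H. Lin, {\em Exponential rank of \CA s with real rank zero and the Brown--Pedersen conjectures}, J. Funct. Anal. {\bf 114} (1993), 1--11.

\bibitem{Lin13} H. Lin, {\em Exponential rank and exponential length for ${\cal Z}$-stable simple \CA s}, arXiv:1301.0356.

\bibitem{Liv} M. S. Liv\v{s}ic, {\em Operators, oscillations, waves (open systems)}, Transl. Math. Monogr. {\bf 34}, Amer. Math. Soc., 1973.

\bibitem{Mi} J. Milnor, {\em Morse theory}, Ann. of Math. Stud. {\bf 51}, Princeton University Press, 1963.

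\bibitem{NR} P. W. Ng and L. Robert, {\em Sums of commutators in pure \CA s}, M\"unster J. Math. {\bf 9} (2016), 121--154.

\bibitem{OAI} OpenAI, {\em Cuntz comparison and Jiang--Su absorption}, preprint, 2026, github.com/openai/math.

\bibitem{PW} Q. Pan and K. Wang, {\em About the bound of the $C^*$ exponential length}, arXiv:1212.6809.

\bibitem{Ph94} N. C. Phillips, {\em Approximation by unitaries with finite spectrum in purely infinite \CA s}, J. Funct. Anal. {\bf 120} (1994), 98--106.

\bibitem{Ph95} N. C. Phillips, {\em Exponential length and traces}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 125} (1995), 13--29.

\bibitem{Ph02} N. C. Phillips, {\em Real rank and exponential length of tensor products with ${\cal O}_\infty$}, J. Operator Theory {\bf 47} (2002), 117--130.

\bibitem{Ri} J. R. Ringrose, {\em Exponential length and exponential rank in \CA s}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 121} (1992), 55--71.

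\bibitem{Rob} L. Robert, {\em Classification of inductive limits of $1$-dimensional NCCW complexes}, Adv. Math. {\bf 231} (2012), 2802--2836.

\bibitem{Ro92} M. R\o rdam, {\em On the structure of simple \CA s tensored with a UHF-algebra, II}, J. Funct. Anal. {\bf 107} (1992), 255--269.

\bibitem{Ro04} M. R\o rdam, {\em The stable and the real rank of ${\cal Z}$-absorbing \CA s}, Internat. J. Math. {\bf 15} (2004), 1065--1084.

\bibitem{RW} M. R\o rdam and W. Winter, {\em The Jiang--Su algebra revisited}, J. Reine Angew. Math. {\bf 642} (2010), 129--155.

\bibitem{Th} H. Thiel, {\em Ranks of operators in simple \CA s with stable rank one}, Comm. Math. Phys. {\bf 377} (2020), 37--76.

\bibitem{Tho} K. Thomsen, {\em Traces, unitary characters and crossed products by $\Z$}, Publ. Res. Inst. Math. Sci. {\bf 31} (1995), 1011--1029.

\bibitem{To} A. S. Toms, {\em Flat dimension growth for \CA s}, J. Funct. Anal. {\bf 238} (2006), 678--708.

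\end{thebibliography}

\end{document}
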